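\documentclass[reqno,12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbF}{\mathbb F}
\newcommand{\mcA}{\mathcal A}
\newcommand{\mcU}{\mathcal U}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\vcd}{\operatorname{vcd}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\uE}{\underline E}
\newcommand{\oC}{\overline C}
\newcommand{\oH}{\overline H}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[The dimension of proper actions]{Brown's question on the dimension of proper actions on contractible complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In 1977, K.~S.~Brown asked whether a group of virtual cohomological dimension $n$ acts properly on a contractible complex of dimension $n$. We show that the answer is negative for every $n\geq 2$, even for acyclic complexes and for groups with a torsion-free subgroup of index two.

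We also find the correct bound. An extension of a group of cohomological dimension $n\geq 3$ by a finite group $F$ acts properly on a contractible complex of dimension $n+r$, where $r$ is the largest rank of an elementary abelian subquotient of $F$. This is optimal for every $F$ as soon as $n\geq 2r$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Notation}
A \emph{$G$-complex} will mean a $G$-CW-complex for a discrete group $G$. It is \emph{proper} if its cell stabilizers are finite. We write $\uE G$ for a proper $G$-complex on which every finite subgroup has a contractible fixed set. If $\Gamma\leq G$ is torsion-free and of finite index, then $\vcd G=\cd\Gamma$. The \emph{sectional rank} of a finite group is the largest $r$ such that $(\bbZ/p)^r$ is a subquotient of it for some prime $p$.

\subsection*{Introduction}
By a theorem of Eilenberg and Ganea, a group of cohomological dimension $n\geq 3$ acts freely on a contractible complex of dimension $n$. Serre showed that a group with $\vcd G=n<\infty$ acts properly on a finite-dimensional contractible complex, but his construction multiplies the dimension by the index of a torsion-free subgroup. Brown asked whether dimension $n$ is always enough, see \cite{Brown79} and \cite[Section~VIII.11]{Brown}.

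This is so for $n\leq 1$, see \cite{Dunwoody}. The stronger assertion that $\uE G$ has an $n$-dimensional model was disproved by Leary and Nucinkis \cite{LN}, and for groups with a cocompact $\uE G$ by Leary and Petrosyan \cite{LP}. These results do not decide the original question, since fixed sets in a contractible complex need not be contractible. Leary and Petrosyan also answered the original question negatively for $n=2$. Their obstruction is of the Eilenberg--Ganea kind: the groups have Bredon cohomological dimension two. On the positive side, Mart\'\i nez-P\'erez and Nucinkis \cite{MPN} proved the algebraic analogue of Brown's assertion for Mackey functors. To our knowledge, the question has remained open for every $n\geq 3$.

We answer it, and we determine how many extra dimensions a given finite quotient can cost. In particular, we obtain groups with $\vcd G=2k$ that need dimension $3k$.

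One step of the upper bound, Lemma~\ref{l:transfer}, parallels the method of Vok\v r\'\i nek \cite{Vokrinek}. He takes a chain equivalence with a small complex that ignores a group action, transfers the action along it up to coherent homotopy, and makes the result strict by a bar construction. This preserves finite type but loses finite dimension, because the bar construction of a finite group is infinite. He notes that the method also works for categories. We use a similar transfer for posets of finite subgroups, whose normalized bar constructions have finite length.

\subsection*{Outline}
The singular set of an action is recovered from the individual fixed sets by a bar construction. When the stabilizers are $p$-groups, it is enough to use elementary abelian subgroups, as in the work of Brown and Quillen \cite{Brown,Quillen}. Replacing each fixed set by a resolution of length $n$ and transferring the differential, we get the bound $n+r$ modulo $p$. A localization then combines the primes. Related inductions on the finite subgroups were used to estimate the dimension of $\uE G$ in \cite{CK,Luck,MP}.

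The same bar construction turns the non-equivariant equivalences provided by Smith theory into an equivariant one. This gives an obstruction, with coefficients in $\bbF_p$, that applies to all contractible proper $G$-complexes. To realize it, we use the reflection trick of Davis \cite{Davis} and lower the cohomological dimension as in \cite{Bestvina,BLN,LP}. The new ingredient is a single attaching map, \eqref{e:attaching} below. It is split injective on chains, but ceases to be so modulo $p$ once the singular cells are discarded.

The results are stated in Section~\ref{s:statement} and proved in Sections~\ref{s:upper} and~\ref{s:lower}.

\section{Basic conventions}

The ring $R$ is $\bbZ$ or $\bbF_p$. Chain complexes are non-negatively graded and $[\partial,f]=\partial f-(-1)^{|f|}f\partial$. A space is \emph{$R$-acyclic} if it has the $R$-homology of a point.

For a complex $D$ of projective $RG$-modules, $\dim_{RG}D\leq d$ means that
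\[H^j(D;M)=H^j\Hom_{RG}(D,M)=0\]
for all $j>d$ and all modules $M$. Equivalently, $D$ is exact above degree $d$ and $\coker\partial_{d+1}$ is projective. The same equivalence holds for modules over a small category.

We use three classical facts.
\begin{enumerate}
\item[--] (Smith) The fixed set of a finite $p$-group acting on a finite-dimensional $\bbF_p$-acyclic complex is $\bbF_p$-acyclic \cite[Section~VII.10]{Brown}.
\item[--] (Serre) If $\vcd G<\infty$, there is a finite-dimensional contractible proper $G$-complex \cite[Section~VIII.11]{Brown}.
\item[--] Every proper $G$-complex has a $G$-map to $\uE G$, unique up to $G$-homotopy.
\end{enumerate}

\section{Proper actions and their dimension}\label{s:statement}

\subsection*{Definitions}
The \emph{singular set} $X^\sing$ of a $G$-complex consists of the points with non-trivial stabilizer. The complex
\[\oC(X)=C_*(X,X^\sing;R)\]
consists of free $RG$-modules. For a right $RG$-module $M$, we put
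\[\oH_*(X;M)=H_*(M\otimes_{RG}\oC(X)),\]
and similarly for pairs. These groups are $G$-homotopy invariant, have the usual long exact sequences and vanish above the dimension of $X$.

\subsection*{The statement of the main theorem}

\begin{theorem}\label{t:main}
Let $F$ be a finite group of sectional rank $r$.
\begin{enumerate}
\item[(a)] For every extension $1\to\Gamma\to G\to F\to 1$ with $\cd\Gamma=n<\infty$, there is a contractible proper $G$-complex of dimension at most $\max(4,n+r)$.
\item[(b)] Let $(\bbZ/p)^k$ be a subquotient of $F$, where $k\geq 1$, and let $n\geq 2k$. There is a group $G=\Gamma\rtimes F$, where $\Gamma$ has a finite classifying space and $\cd\Gamma=n$, such that every $\bbF_p$-acyclic proper $G$-complex has dimension at least $n+k$.
\end{enumerate}
\end{theorem}

Thus the bound $n+r$ is exact for all $n\geq\max(3,2r)$. The smallest case of (b) already answers Brown's question.

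\begin{corollary}\label{c:main}
For every prime $p$ and every $n\geq 2$, there is a group $\Gamma\rtimes\bbZ/p$ of virtual cohomological dimension $n$, with $\Gamma$ torsion-free, that has no proper action on an acyclic complex of dimension $n$.
\end{corollary}

\subsection*{Estimating the dimension}
Two algebraic lemmas will be needed for (a). The first is a standard extension of Serre's theorem.

\begin{lemma}\label{l:serre}
Let $\Gamma\leq G$ have finite index and $\cd\Gamma<\infty$. Let $D$ be a complex of free $RG$-modules with $\dim_{R\Gamma}D\leq d$. Suppose that $\dim_{\bbF_qV}D/qD<\infty$ for every prime $q$ and every finite $q$-subgroup $V\leq G$. Then $\dim_{RG}D\leq d$.
\end{lemma}

\begin{proof}
The module $\Omega=\coker\partial_{d+1}$ is $R\Gamma$-projective, hence $R$-free, and the part of $D$ in degrees $\geq d$ resolves it. So $\Omega/q\Omega$ has finite projective dimension over $\bbF_qV$ and is therefore free. By the Nakayama--Rim theory \cite[Section~VI.8]{Brown}, an $R$-free module with this property is projective over $RH$ for every finite $H\leq G$.

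Tensoring $\Omega$ with the chains of Serre's complex now gives a projective $RG$-resolution of finite length. Let $e$ be the projective dimension of $\Omega$. The functor $\operatorname{Ext}^e_{RG}(\Omega,-)$ is right exact, and every module is a quotient of one coinduced from $\Gamma$. Hence $\operatorname{Ext}^e_{R\Gamma}(\Omega,-)\neq 0$, which forces $e=0$.
\end{proof}

\begin{lemma}\label{l:completion}
Let $D$ be a complex of free $\bbZ G$-modules such that $D[1/p]$ is exact. If $\dim_{\bbF_pG}D/pD\leq d$, then $\dim_{\bbZ G}D\leq d$.
\end{lemma}

\begin{proof}
Every module is a quotient of a free one by a $\bbZ$-torsion-free submodule. It is thus enough to show $H^j(D;M)=0$ for $j>d$ and $M$ torsion-free.

Let $\widehat M$ be the $p$-adic completion. The kernel and cokernel of $M\to\widehat M$ are $\bbZ[1/p]$-modules and $D[1/p]$ is contractible, so we may replace $M$ by $\widehat M$. By the hypothesis modulo $p$, a cocycle $f_0$ of degree $j$ can be written as $f_0=g_0\partial+pf_1$. Since $\widehat M$ has no $p$-torsion, $f_1$ is again a cocycle. Continuing, we obtain $f_0=(\sum_ip^ig_i)\partial$.
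\end{proof}

\section{Bar construction}

\subsection*{Posets of subgroups}
Let $\mcA_p(G)$ be the poset of non-trivial finite elementary abelian $p$-subgroups of $G$. We identify a poset with its order complex. The following observations go back to \cite{Quillen}.

\begin{lemma}\label{l:quillen}
Let $V\leq G$ be a non-trivial finite $p$-group. Then $\mcA_p(V)$ and the fixed set $\mcA_p(G)^V$ of the conjugation action are contractible.
\end{lemma}

\begin{proof}
Choose a central subgroup $C\leq V$ of order $p$. The first poset is contracted by $U\leq UC\geq C$ and the second by $U\geq U^V\leq U^VC\geq C$.
\end{proof}

\subsection*{Bar construction}
Let $X$ be a proper $G$-complex and $\mcA$ a conjugation invariant set of non-trivial finite subgroups. Put $X^\mcA=\bigcup_{V\in\mcA}X^V$ and
\[B(\mcA,X)=\bigoplus_{j\geq 0}\ \bigoplus_{V_0<\cdots<V_j}C_*(X^{V_j};R)[j],\]
where $[j]$ raises degrees by $j$. The differential is $\partial+\delta$. Here $\partial$ is $(-1)^j$ times the cellular differential and $\delta=\sum_i(-1)^id_i$. The operator $d_i$ omits $V_i$; for $i=j$ it also applies the inclusion $X^{V_j}\subseteq X^{V_{j-1}}$. We have $\delta^2=0$ and $[\partial,\delta]=0$. The inclusions of the summands with $j=0$ define an $RG$-linear augmentation $\varepsilon\colon B(\mcA,X)\to C_*(X^\mcA;R)$.

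\begin{lemma}\label{l:bar}
The augmentation is a quasi-isomorphism in each of the following cases:
\begin{enumerate}
\item[(i)] $\mcA$ consists of all non-trivial finite subgroups;
\item[(ii)] $\mcA=\mcA_p(G)$ and every stabilizer is a $p$-group or has order prime to $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Filter both sides by the skeleta of $X$. On the filtration quotients, $\varepsilon$ is the sum, over the cells $c$ of $X^\mcA$, of the augmentations of the posets $\{V\in\mcA\mid V\leq G_c\}$. These posets have a largest element in case (i), and are contractible by Lemma~\ref{l:quillen} in case (ii).
\end{proof}

\subsection*{The obstruction}

\begin{proposition}\label{p:obstruction}
Let $Z$ be a $G$-complex whose stabilizers are finite $p$-groups. Suppose that $\oH_m(Z;M)\to\oH_m(\uE G;M)$ is non-zero for some right $\bbF_pG$-module $M$. Then every $\bbF_p$-acyclic proper $G$-complex $X$ has dimension at least $m$.
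\end{proposition}

\begin{proof}
We may assume that $X$ is finite-dimensional, and we take $R=\bbF_p$. The projection $Z\times X\to Z$ is a homology isomorphism on the fixed set of every finite subgroup $V$. If $V$ is a $p$-group, this is Smith's theorem; otherwise both fixed sets are empty.

Filtering by $j$, we see that the projection induces a quasi-isomorphism of the bar constructions in Lemma~\ref{l:bar}(i). It is thus a homology isomorphism on the singular sets, and $\oC(Z\times X)\to\oC(Z)$ is a quasi-isomorphism. As both complexes are free, it is an $\bbF_pG$-linear homotopy equivalence.

Consequently, $\oH_m(Z\times X;M)\to\oH_m(\uE G;M)$ is non-zero. This map factors through $\oH_m(X;M)$, by the uniqueness of maps to $\uE G$.
\end{proof}

\section{Transfer of the structure}

In this section, $\Gamma\leq G$ is a subgroup with $\cd\Gamma\leq n$. It acts freely on every proper $G$-complex. The formula in the next proof is that of the perturbation lemma \cite{Gugenheim}. It plays the role of the shuffle formula of \cite{Vokrinek}, with the inclusions of fixed sets in place of the group elements.

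\begin{lemma}\label{l:transfer}
Suppose that $X^V$ is $R$-acyclic for every $V\in\mcA$ and that chains in $\mcA$ have at most $r$ elements. Then $\dim_{R\Gamma}B(\mcA,X)\leq n+r-1$.
\end{lemma}

\begin{proof}
Let $a=(V_0<\cdots<V_j)$ be a chain with stabilizer $\Gamma_a$ in $\Gamma$. The complex $C_*(X^{V_j};R)$ is a free $R\Gamma_a$-resolution of $R$, so it is homotopy equivalent to a projective complex of length $n$. Choose such an equivalence for one chain in each orbit and induce it up to $\Gamma$. We obtain a projective $R\Gamma$-complex $(N,\partial)$ concentrated in degrees $\leq n+r-1$, a homotopy equivalence $\beta\colon N\to(B,\partial)$ with homotopy inverse $\alpha$, and a homotopy $\eta$ with $[\partial,\eta]=\beta\alpha-1$. All these maps preserve $j$, but they are unrelated to $\delta$.

Since $\delta$ lowers $j$, the sum
\[\Delta=\delta+\delta\eta\delta+\delta\eta\delta\eta\delta+\cdots=(1-\delta\eta)^{-1}\delta\]
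is finite. Apply $[\partial,-]$ to $\Delta=\delta+\delta\eta\Delta$ and use $\delta\Delta=0$. This gives $(1-\delta\eta)[\partial,\Delta]=-\delta\beta\alpha\Delta$, that is,
\[[\partial,\Delta]=-\Delta\beta\alpha\Delta.\]
It follows that $\partial'=\partial+\alpha\Delta\beta$ is a differential on $N$. For $\beta'=\beta+\eta\Delta\beta$, we compute
\begin{align*}
(\partial+\delta)\beta' & =\beta\partial+\Delta\beta+(\beta\alpha-1-\eta\partial)\Delta\beta \\
& =\beta\partial+\beta\alpha\Delta\beta+\eta\Delta\beta\partial+\eta\Delta\beta\alpha\Delta\beta=\beta'\partial'.
\end{align*}
So $\beta'\colon(N,\partial')\to(B,\partial+\delta)$ is a chain map. It induces $\beta$ on the quotients of the filtration by $j$. Hence it is a quasi-isomorphism of projective complexes, and thus a homotopy equivalence.
\end{proof}

\begin{proposition}\label{p:mod_p}
Suppose that the elementary abelian $p$-subgroups of $G$ have rank at most $r$, and put $\mcA=\mcA_p(G)$. Let $X$ be as in Lemma~\ref{l:bar}(ii), with $X^V$ being $\bbF_p$-acyclic for every finite $p$-subgroup $V$, including $V=1$. Then, with coefficients in $\bbF_p$,
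\begin{enumerate}
\item[(i)] $\dim_{\bbF_p\Gamma}C_*(X^\mcA)\leq n+r-1$ and $\dim_{\bbF_p\Gamma}C_*(X,X^\mcA)\leq n+r$;
\item[(ii)] $\dim_{\bbF_pV}C_*(X,X^\mcA)<\infty$ for every finite $p$-subgroup $V$.
\end{enumerate}
\end{proposition}

\begin{proof}
The first inequality in (i) follows from Lemmas~\ref{l:bar} and~\ref{l:transfer}. It implies the second, because $C_*(X)$ is a free resolution of $\bbF_p$ over $\bbF_p\Gamma$.

For (ii), note that $V$ acts freely outside $X^\mcA$. The augmentations of the fixed sets give a quasi-isomorphism $B(\mcA,X)\to C_*(\mcA)$. Hence $C_*(X,X^\mcA)$ is $G$-equivariantly quasi-isomorphic to a shift of the augmented chain complex of the finite-dimensional complex $\mcA$. This settles $V=1$.

If $V\neq 1$, let $\mcA'$ be the union of the $\mcA^U$ for $1\neq U\leq V$. These finitely many subcomplexes are closed under intersection and are contractible by Lemma~\ref{l:quillen}, so $\mcA'$ is acyclic. The augmented chain complex of $\mcA$ is therefore quasi-isomorphic to $C_*(\mcA,\mcA')$, a bounded complex of free $\bbF_pV$-modules.
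\end{proof}

\section{Strict actions of small dimension}\label{s:upper}

Let $G$, $\Gamma$, $n$ and $r$ be as in Theorem~\ref{t:main}(a), and put $d=\max(4,n+r)$. We first construct an infinite-dimensional complex with suitable fixed sets.

\subsection*{Separating the primes}
Let $p$ be a prime for which $G$ has an element of order $p$, and let $P$ range over the non-trivial finite $p$-subgroups. Start with orbits $G/P$ of vertices. Attach orbits $G/P\times D^1$ to connect all the $P$-fixed sets, and then orbits $G/P\times D^2$ to make them simply connected. Call the resulting $2$-dimensional $G$-complex $A_p$.

For $i\geq 1$, let $M_i=S^i\cup_pD^{i+1}$ be the Moore space. For every $P$, every $i$ and every cellular map $M_i\to A_p^P$, attach $G/P\times\operatorname{cone}(M_i)$ along the induced $G$-map. Repeat this with the new complex, countably many times, and let $S_p$ be the union.

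Each $S_p^P$ is simply connected, and every map $M_i\to S_p^P$ is null-homotopic. By the Puppe sequence, the homotopy groups of $S_p^P$ are uniquely $p$-divisible. The same then holds for its reduced homology, so $S_p^P$ is $\bbF_p$-acyclic. On the other hand, the relative chain complex of each attached cone becomes exact when $p$ is inverted.

Finally, attach free orbits of cells to $\coprod_pS_p$ to obtain a contractible complex $X$. Its stabilizers have prime power order, $X^{\mcA_p(G)}=S_p$, and its non-empty fixed sets are simply connected.

\begin{lemma}\label{l:weyl}
Let $H\leq G$ be finite, and regard $X^H$ as a complex with an action of $G'=N_G(H)/H$. Then $\dim_{\bbZ G'}\oC(X^H)\leq d$.
\end{lemma}

\begin{proof}
If the order of $H$ is not a prime power, $X^H$ is empty.

Let $H$ be a non-trivial $p$-group. The group $N_\Gamma(H)$ embeds in $G'$ with finite index. The finite subgroups of $G$ embed in $F$, so those of $G'$ are subquotients of $F$. All stabilizers of the $G'$-complex $X^H$ are $p$-groups. Thus Proposition~\ref{p:mod_p} and Lemma~\ref{l:serre} show that $D=\oC(X^H)$ satisfies $\dim_{\bbF_pG'}D/pD\leq n+r$.

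The cells of $A_p$ span a free subcomplex $D'\subseteq D$ of length $2$. The quotient $D''$ is free and has dimension at most $\max(3,n+r)$ modulo $p$. It is filtered by sums of the relative chain complexes of cones on Moore spaces, so $D''[1/p]$ is exact. Lemma~\ref{l:completion} gives $\dim_{\bbZ G'}D''\leq d$, and the same bound follows for $D$.

Now let $H=1$. By Proposition~\ref{p:mod_p}(i),
\[\dim_{\bbF_p\Gamma}C_*(S_p,A_p;\bbF_p)\leq\max(3,n+r-1)=d-1.\]
By Lemma~\ref{l:completion}, the same bound holds over $\bbZ\Gamma$ for $C_*(S_p,A_p)$, and hence for $C_*(S_p)$. Since $\dim_{\bbZ\Gamma}C_*(X)\leq n$, we get $\dim_{\bbZ\Gamma}\oC(X)\leq d$.

It remains to check the other hypothesis of Lemma~\ref{l:serre} for a non-trivial finite $q$-subgroup $V$. With coefficients in $\bbF_q$, there is an exact sequence of free $\bbF_qV$-complexes
\[0\to\bigoplus_{p\neq q}C_*(S_p)\to C_*(X,S_q)\to\oC(X)\to 0.\]
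The first term is quasi-isomorphic to the free complex $\bigoplus_{p\neq q}C_*(A_p)$ of length $2$. The second has finite dimension by Proposition~\ref{p:mod_p}(ii). So the third has finite dimension too.
\end{proof}

\subsection*{The proof of Theorem~\ref{t:main}(a)}
We finish by the equivariant form of Wall's argument \cite{Wall}. Consider modules over the orbit category of finite subgroups, i.e.\ contravariant functors from it to abelian groups. The assignment $G/H\mapsto C_*(X^H)$ is a complex $C$ of free modules.

Any module has a finite filtration whose quotients are supported on subgroups of a single order. For such a quotient $M$,
\[\Hom(C,M)=\prod_H\Hom_{N_G(H)/H}\big(\oC(X^H),M(G/H)\big),\]
where $H$ runs over representatives of the conjugacy classes of that order. By Lemma~\ref{l:weyl}, $C$ has dimension at most $d$. Writing $Y$ for the $(d-1)$-skeleton of $X$, we conclude that the module
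\[\Omega=\coker\partial_{d+1},\qquad\Omega(G/H)=H_d(X^H,Y^H),\]
is projective.

Let $\Phi$ be a countable sum of copies of $C_d$. Then $\Omega\oplus\Phi\cong\Phi$ by the Eilenberg swindle. For each basis element of $\Phi$, of type $G/H$ say, attach $G/H\times D^d$ to $X$ by identifying a boundary point of $D^d$ with an $H$-fixed vertex. This preserves the $G$-homotopy type and adds $\Phi$ to $\Omega$. We may thus assume that $\Omega$ is free.

The non-empty fixed sets $Y^H$ are simply connected, so $\Omega(G/H)=\pi_d(X^H,Y^H)$ by the Hurewicz theorem. Attach orbits of $d$-cells to $Y$ according to a basis of $\Omega$. We obtain a simply connected proper $G$-complex $X'$ of dimension at most $d$ and a map $(X',Y)\to(X,Y)$ which is an isomorphism on $H_d$. Both pairs have no other homology, as $X$ is contractible. Hence $X'$ is acyclic and therefore contractible.\qed

\section{Groups that need the extra dimensions}\label{s:lower}

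Fix a prime $p$ and an integer $n\geq 2$.

\subsection*{The attaching map}
Let $K=C*\langle t\rangle$, where $C=\langle\sigma\rangle$ has order $p$ and $t$ has infinite order. Put
\[\nu=1+\sigma+\cdots+\sigma^{p-1}\in\bbZ K.\]
Let $T$ be the Bass--Serre tree with vertex set $K/C$ and one free orbit of edges. It is a model for $\uE K$.

Wedge two orbits of spheres onto the vertices of $T$, namely $K/C\times S^{n-1}$ and $K\times S^{n-1}$. The $(n-1)$-st homology of the resulting complex $L_0$ is $\bbZ[K/C]\,z\oplus\bbZ K\,y$, and all its elements are spherical. Form $L$ by attaching one free orbit of $n$-cells with
\begin{equation}\label{e:attaching}
\partial e=z+(1-\nu t)\,y.\tag{$*$}
\end{equation}
Let $M=\bbF_p[C]$ be the right $K$-module on which $\sigma$ acts by multiplication and $t$ acts by some $\bbF_p$-linear automorphism taking $\nu$ to $1$.

\begin{lemma}\label{l:attaching}
The differential $C_n(L,T)\to C_{n-1}(L,T)$ is split injective over $\bbZ K$, while $\oH_n(L,T;M)\neq 0$.
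\end{lemma}

\begin{proof}
Since $\sigma\nu=\nu$, there is a $\bbZ K$-linear map with $z\mapsto\nu t\,e$ and $y\mapsto e$. It sends $\partial e$ to $e$.

In $\oC(L,T)$, the singular cell $z$ is zero. So $M\otimes_{\bbF_pK}\oC(L,T)$ is the complex $M\to M$ given by right multiplication by $1-\nu t$. Its kernel contains the element $1\in M$.
\end{proof}

We replace $L$ by a simplicial complex as follows. Triangulate the spheres of $L_0$ as boundaries of simplices, approximate the attaching map by a simplicial one, and attach a free orbit of simplicial mapping cones. Then subdivide barycentrically. This changes neither the dimension nor the $K$-homotopy type relative to $T$.

Now $L$ is a flag complex, the set $I$ of $K$-orbits of its vertices is finite, and adjacent vertices lie in different orbits. In particular, an element of $K$ that preserves a simplex fixes it pointwise. The sphere $z$ is a full subcomplex.

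Let $L'$ be the barycentric subdivision of $L$, and let $Q\supseteq L'$ be the mapping cylinder of a cellular $K$-map $L'\to T$. This is a cocompact model for $\uE K$ of dimension $n+1$. The inclusion $T\subseteq L\subseteq Q$ is a $K$-homotopy equivalence. So $C_*(Q,L)$ is $\bbZ K$-homotopy equivalent to the shift $C_*(L,T)[1]$, and Lemma~\ref{l:attaching} gives:
\begin{enumerate}
\item[(Q1)] $C_*(Q,L)$ is $\bbZ K$-homotopy equivalent to a complex concentrated in degree $n$;
\item[(Q2)] $\oH_{n+1}(Q,L;M)\neq 0$.
\end{enumerate}

\subsection*{The reflection trick}
Let $W$ be the right-angled Coxeter group of $L$. It has an involutive generator for each vertex, and adjacent vertices commute. For a vertex $v$, the \emph{mirror} $L_v$ is its closed star in $L'$. For $x\in Q$, the set $S(x)=\{v\mid x\in L_v\}$ is empty or spans a simplex; let $W_x$ be the finite subgroup that it generates. The basic construction of Davis is
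\[E=\mcU(W,Q)=(W\times Q)/\sim,\qquad(w,x)\sim(w',x)\ \text{ if }\ w^{-1}w'\in W_x.\]
The group $W\rtimes K$ acts on $E$ properly and cocompactly, with $g[w,x]=[gwg^{-1},gx]$ for $g\in K$.

The space $E$ is contractible \cite[Chapter~8 and Section~11.1]{Davis}. Indeed, add the contractible chambers $wQ$ in the order of the word length $\ell(w)$. For $w\neq 1$, the set
\[\operatorname{In}(w)=\{v\mid\ell(wv)<\ell(w)\}\]
spans a simplex, and $wQ$ is attached along the contractible union of the corresponding mirrors.

Sending each vertex to its orbit defines a $K$-invariant homomorphism $W\to(\bbZ/2)^I$, injective on every $W_x$. Let $W_0$ be its kernel, and let $K_0$ be the kernel of the retraction $K\to C$ with $t\mapsto 1$. We put
\[\Gamma_n=W_0\rtimes K_0,\qquad G_n=W_0\rtimes K=\Gamma_n\rtimes C.\]
Both are normal subgroups of finite index in $W\rtimes K$. The stabilizer of $[w,x]$ in $G_n$ is $wK_xw^{-1}$. In particular, $\Gamma_n$ acts freely and has a finite classifying space.

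\begin{proposition}\label{p:example}
The complex $E$ is a model for $\uE G_n$. Moreover, $\cd\Gamma_n\leq n$ and $\oH_{n+1}(E;M)\neq 0$, where $G_n$ acts on $M$ through $K$.
\end{proposition}

\begin{proof}
A non-trivial finite subgroup of $G_n$ has order $p$. By Smith's theorem it fixes a point, so it is conjugate to $C$ in $W\rtimes K$. For the first claim, it is thus enough to show that $E^\sigma$ is contractible.

If $w\in W$ is fixed by $\sigma$, then $\sigma$ preserves the simplex $\operatorname{In}(w)$ and so fixes it pointwise. By induction on the length, $W^\sigma$ is the Coxeter group of the full subcomplex $L^\sigma$. If $[w,x]$ is fixed by $\sigma$, then so are $x$ and the unique shortest element of $wW_x$. Therefore $E^\sigma=\mcU(W^\sigma,Q^\sigma)$, which is contractible because $Q^\sigma$ is.

Next, the subcomplex $E_0=\mcU(W,L)$ has dimension $n$, and $C_*(E,E_0)$ is the complex induced from $C_*(Q,L)$ along $K\leq W\rtimes K$. By (Q1), it has no $\Gamma_n$-equivariant cohomology above degree $n$, whatever the coefficients. The same is then true for $C_*(E)$, so $\cd\Gamma_n\leq n$.

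Finally, $M\otimes_{\bbF_pG_n}\oC(E)=M\otimes_{\bbF_pK}\oC(W_0\backslash E)$. The $K$-complex $W_0\backslash E$ consists of copies $uQ$, for $u\in(\bbZ/2)^I$, glued along their mirrors. By (Q2), there is a non-zero chain $c\in M\otimes_{\bbF_pK}\oC_{n+1}(Q)$ whose boundary is supported in $L'$. Consider
\[\widetilde c=\sum_{u\in(\bbZ/2)^I}(-1)^{|u|}\,uc,\]
where $|u|$ is the number of non-zero coordinates of $u$. Every simplex of $L'$ lies in a mirror and is thus fixed by one of the standard generators of $(\bbZ/2)^I$. Hence the terms of $\partial\widetilde c$ cancel in pairs. The copies $uQ$ have no $(n+1)$-cell in common, so $\widetilde c\neq 0$. As $E$ has dimension $n+1$, the cycle $\widetilde c$ is not a boundary.
\end{proof}

\subsection*{The proof of Theorem~\ref{t:main}(b)}
Write $n=n_1+\cdots+n_k$ with all $n_i\geq 2$, and put
\[\Gamma'=\Gamma_{n_1}\times\cdots\times\Gamma_{n_k},\qquad G'=G_{n_1}\times\cdots\times G_{n_k}=\Gamma'\rtimes(\bbZ/p)^k.\]
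Then $\Gamma'$ has a finite classifying space and $\cd\Gamma'\leq n$. In the $i$-th factor, the Coxeter group of the sphere $z$ acts properly and cocompactly on a contractible $n_i$-manifold, its Davis complex. So $\Gamma'$ contains the fundamental group of a closed aspherical $n$-manifold, and $\cd\Gamma'=n$.

The product $E'$ of the complexes of Proposition~\ref{p:example} is a model for $\uE G'$, and its stabilizers are $p$-groups. A product cell is free exactly when all its factors are, so $\oC(E')$ is the tensor product of the complexes $\oC$ of the factors. By the K\"unneth formula over $\bbF_p$,
\[\oH_{n+k}(E';M^{\otimes k})\neq 0.\]
Proposition~\ref{p:obstruction} with $Z=E'$ shows that every $\bbF_p$-acyclic proper $G'$-complex has dimension at least $n+k$.

For a general $F$, choose subgroups $U\trianglelefteq P\leq F$ with $P/U\cong(\bbZ/p)^k$. Passing to a Sylow subgroup, we may assume that $P$ is a $p$-group. Let it act on $\Gamma'$ through $P/U$ and put
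\[G=(\Gamma'\rtimes P)*_PF.\]
The kernel $\Gamma$ of the retraction $G\to F$ is a free product of $[F:P]$ copies of $\Gamma'$. It therefore has a finite classifying space and $\cd\Gamma=n$.

Let $X$ be a finite-dimensional $\bbF_p$-acyclic proper $G$-complex. By Smith's theorem, $X^U$ is $\bbF_p$-acyclic, and $(\Gamma'\rtimes P)/U=G'$ acts on it properly. Hence $\dim X\geq n+k$.\qed

\section{Notes}

\subsection*{A note on hyperbolic groups}
If the finite quotient is not prescribed, the examples can be taken to be finite extensions of finitely generated right-angled Coxeter groups.

Let $K_1$ be the kernel of the action of $K$ on $M$. It is torsion-free and $\widehat K=K/K_1$ is finite. After further barycentric subdivisions, $\widehat L=K_1\backslash L$ is a finite flag complex in which adjacent vertices lie in different $\widehat K$-orbits. Let $\widehat W$ be its Coxeter group. By Lemma~\ref{l:attaching}, and since $T$ is an equivariant retract of $L$, we have $H^n(\widehat L;\bbZ)=0$ and $H^{n-1}(\widehat L;\bbZ)\neq 0$. The number $\vcd\widehat W$ is the largest $j$ such that $\widetilde H^{j-1}$ is non-zero for $\widehat L$ or for the complement of one of its simplices \cite[Section~8.5]{Davis}. Thus $\vcd\widehat W=n$.

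Define $\widehat W_0$ as before. The group $\widehat W_0\rtimes\widehat K$ acts on $Z=\mcU(\widehat W,K_1\backslash Q)$ with stabilizers of order $1$ or $p$, and the same alternating sum shows $\oH_{n+1}(Z;M)\neq 0$. Collapsing the end $K_1\backslash T$ of the mapping cylinder maps $Z$ to the Davis complex of $\widehat W$, which is a model for $\uE$. This map is bijective on $(n+1)$-cells, so it is injective on $\oH_{n+1}$. By Proposition~\ref{p:obstruction}, $\widehat W\rtimes\widehat K$ has no proper action on an $\bbF_p$-acyclic complex of dimension $n$.

For $n\leq 3$, one may first apply to $\widehat L$ the flag-no-square subdivision of \cite{PS}. It is defined simplex by simplex and is therefore equivariant. Then $\widehat W$ is hyperbolic by Moussong's theorem \cite[Section~12.6]{Davis}. So Brown's question has a negative answer for hyperbolic groups of virtual cohomological dimension three.

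\subsection*{A note on the range $n<2r$}
Here Theorem~\ref{t:main} gives examples that need dimension $n+\lfloor n/2\rfloor$, and we do not know the optimal bound. In particular, we do not decide whether there is an upper bound that depends on $n$ alone.

\end{document}
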